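\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\inv}{^{-1}}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\w}{\widetilde}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pr}{pr}

\title[Hodge numbers as real Betti numbers]{Hodge numbers as Betti numbers of real complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


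\begin{document}

\begin{abstract}
For every dimension and every multidegree $(d_1,\dots,d_r)$ we construct a nonsingular real complete intersection of multidegree $(d_1+2,\dots,d_r+2)$ whose real Betti numbers, over any field, are at least the primitive Hodge numbers of multidegree $(d_1,\dots,d_r)$. Thus the Smith--Thom inequality is sharp up to a shift of the degrees by two. It is also asymptotically sharp, even for rational homology, whenever the degrees are large compared with the number of variables.
\end{abstract}

\maketitle

Let $X\subset\proj^n$ be a nonsingular real complete intersection of dimension $m$ and multidegree $\dd=(d_1,\dots,d_r)$. By the Smith--Thom inequality \cite{thom}, the sum of the mod~2 Betti numbers of $X(\R)$ is at most the total Betti number $B_m(\dd)$ of $X(\C)$. The same bound then holds for the rational Betti numbers. We consider the classical question of how sharp this bound is when the dimension, the codimension and the degrees are all arbitrary.

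Let $h_0^{p,q}(\dd)$ be the primitive Hodge numbers of a complete intersection of dimension $p+q$ and multidegree $\dd$. Our main result (Theorem \ref{main}) gives, for all $m$ and $\dd$, a real complete intersection $X$ of multidegree $\dd+2=(d_1+2,\dots,d_r+2)$ such that
$$
b_p(X(\R);\F)\ \geq\ h_0^{p,m-p}(\dd)
$$
for every $p$ and every field $\F$. We also show that if all the degrees are at least $d\geq3$, then a fraction $1-2n/(d-1)$ of the Smith--Thom bound is attained with no shift (Corollary \ref{ratio}). These results fall short of exact sharpness. We do not prove that $B_m(\dd)$ is attained in multidegree $\dd$, nor that a fixed fraction of it is attained when $\dd$ is fixed and $m\to\infty$.

The mod 2 bound is attained by plane curves \cite{harnack}, by surfaces in $\proj^3$ \cite{viro}, and by threefolds in $\proj^4$ (see Demory \cite{demory}). For fixed $n$, Itenberg and Viro \cite{itenbergviro} constructed hypersurfaces whose mod 2 Betti numbers are asymptotic to the Hodge numbers as the degree tends to infinity. Bertrand \cite{bertrand} extended asymptotic maximality to hypersurfaces and complete intersections in a fixed toric variety. Renaudineau and Shaw \cite{renaudineaushaw} proved that the Hodge numbers bound the Betti numbers of all hypersurfaces obtained by primitive patchworking. Itenberg and Viro have also announced that the mod 2 bound is attained by hypersurfaces of every degree and dimension (see \cite{bertrand,demory}), but to our knowledge no proof has appeared. Their statement would be stronger than ours for the total mod 2 Betti number of a hypersurface. It would not imply ours for other coefficients.

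Our construction rests on Viro's method of expanding a polynomial in one variable with coefficients of very different sizes. The detection of cycles by linking numbers comes from \cite{itenbergviro}. The closest earlier work is that of Arnal \cite{arnal}, who builds cycles as suspensions and joins of cycles in fewer variables and obtains a recursion for the leading terms of the Betti numbers as the degree tends to infinity. What we add is an induction on ordered \emph{families} of polynomials in which the cycles are counted exactly, with no error term depending on the dimension. Apart from its constant term, the resulting recursion is the one satisfied by Hirzebruch's generating series for Hodge numbers.

Section \ref{linksection} introduces links in a box and three ways of constructing them. In section \ref{windowsection} we show that links separated by the equations of $X$ give a direct summand of the homology of $X(\R)$. The polynomials are constructed in section \ref{constructionsection}, and section \ref{mainsection} contains the main theorem and its consequences. The power series identities that we need are collected in the appendix (section \ref{appendix}).

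Homology has integer coefficients unless a field $\F$ is indicated. We write $b_p(Y;\F)$ for $\dim H_p(Y;\F)$ and $b_*(Y;\F)$ for the sum of these numbers. Chains are piecewise linear. A \emph{box} in $\R^a$ is a product of $a$ compact intervals of positive length; the only box in $\R^0$ is the point.

\section{Links}\label{linksection}

In this section we define a link and its weight, which is a homogeneous polynomial in two variables $x$, $y$. All the links that we use are obtained from finite subsets of a line by suspension and join.

\subsection{The weight of a link}
Let $D\subset\R^a$ be a box, $a\geq1$. Let $\alpha$ and $\beta$ be reduced cycles in $D$ with disjoint supports, of dimensions $p$ and $q$, where $p+q=a-1$. Their linking number is the intersection number $\lk(\alpha,\beta)=A\cdot\beta$, where $A$ is any chain in $D$ with $\partial A=\alpha$. It is symmetric in $\alpha$ and $\beta$ up to sign.

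A \emph{link} in $D$ of \emph{bidegree} $(p,q)$ and \emph{rank} $\ell\geq1$ consists of two disjoint compact polyhedra $K,K'\subset D$, called its \emph{halves}, together with reduced $p$-cycles $\alpha_1,\dots,\alpha_\ell$ in $K$ and reduced $q$-cycles $\beta_1,\dots,\beta_\ell$ in $K'$, such that
$$
\lk(\alpha_\mu,\beta_\nu)=\pm\delta_{\mu\nu}.
$$
The \emph{weight} of the link is
\begin{equation}\label{weight}
\ell\,(x^py^q+x^qy^p).
\end{equation}
It is homogeneous of degree $a-1$, and it does not change when the halves are interchanged.

For $e\geq 1$ let
\begin{equation}\label{ce}
c_e=2\left\lfloor \frac{e-1}{2}\right\rfloor .
\end{equation}

\begin{lem}\label{points}
Let $z_0,\dots,z_e$ be a strictly monotone sequence in an interval, $e\geq3$. The points with even index and the points with odd index are the halves of a link of weight $c_e$.
\end{lem}

\begin{proof}
For $1\leq\nu\leq c_e/2$ let $\alpha_\nu=[z_{2\nu}]-[z_0]$ and $\beta_\nu=[z_{2\nu+1}]-[z_{2\nu-1}]$. The segment from $z_0$ to $z_{2\mu}$ contains both points of $\beta_\nu$ if $\nu<\mu$, exactly one if $\nu=\mu$, and neither if $\nu>\mu$.
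\end{proof}

\subsection{Suspension}
Let $(K,K')$ be a link in $D$. Let $T$ be a compact interval and let $z_*$ be an interior point of $T$. Consider the disjoint subsets of $D\times T$ given by
\begin{equation}\label{suspensionsets}
\w K=K\times\{z_*\},\qquad \w K'=(K'\times T)\cup(D\times\partial T).
\end{equation}
We say that $(\w K,\w K')$ is obtained by \emph{suspending the half} $K'$.

\begin{lem}\label{suspension}
The sets \eqref{suspensionsets} are the halves of a link in $D\times T$. If $(K,K')$ has weight $w$, then the weights of the two links obtained by suspending $K$ and by suspending $K'$ add up to $(x+y)w$.
\end{lem}

\begin{proof}
Choose chains $A_\mu$, $B_\nu$ in $D$ with $\partial A_\mu=\alpha_\mu$ and $\partial B_\nu=\beta_\nu$. Let
$$
\w\alpha_\mu=\alpha_\mu\times\{z_*\},\qquad \w\beta_\nu=\partial(B_\nu\times T).
$$
These cycles lie in $\w K$ and $\w K'$, respectively. The first bounds $A_\mu\times\{z_*\}$, and near the level $z_*$ the second coincides with $\beta_\nu\times T$. Therefore $\lk(\w\alpha_\mu,\w\beta_\nu)=\pm A_\mu\cdot\beta_\nu$, and we have a link of rank $\ell$ and bidegree $(p,q+1)$. In the same way, suspending $K$ gives bidegree $(p+1,q)$. The last assertion follows from \eqref{weight}.
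\end{proof}

\subsection{Join}
Let $D_1$, $D_2$ be boxes, and let $T$ be a compact interval with distinct endpoints $z_0$, $z_1$. For $K_1\subset D_1$ and $K_2\subset D_2$ define the \emph{join}
\begin{equation}\label{joinset}
K_1*K_2=(K_1\times D_2\times\{z_0\})\cup(K_1\times K_2\times T)\cup(D_1\times K_2\times\{z_1\}).
\end{equation}
Note that a point $(\xi_1,\xi_2,z)$ of the join satisfies
\begin{equation}\label{joinproperty}
z\neq z_1\implies \xi_1\in K_1,\qquad z\neq z_0\implies \xi_2\in K_2 .
\end{equation}

\begin{lem}\label{join}
Let $(K_1,K_1')$ and $(K_2,K_2')$ be links in $D_1$ and $D_2$, of weights $w_1$ and $w_2$. Each of the pairs
$$
(K_1*K_2,\ K_1'*K_2'),\qquad (K_1*K_2',\ K_1'*K_2)
$$
is the pair of halves of a link in $D_1\times D_2\times T$. The weights of these two links add up to $xy\,w_1w_2$.
\end{lem}

\begin{proof}
Consider the first pair. Its two sets are disjoint by \eqref{joinproperty}. Choose an interior point $z_*$ of $T$, and let $T_0\ni z_0$ and $T_1\ni z_1$ be the two intervals into which it divides $T$. Given reduced cycles $\alpha=\partial A$ in $K_1$ and $\alpha'=\partial A'$ in $K_2$, let
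\begin{equation}\label{joinchain}
\Lambda=A\times A'\times\{z_*\}\ \pm\ \alpha\times A'\times T_0\ \pm\ A\times\alpha'\times T_1 .
\end{equation}
We choose the signs so that the terms $\alpha\times A'\times\{z_*\}$ and $A\times\alpha'\times\{z_*\}$ cancel in $\partial \Lambda$. Then
$$
\alpha*\alpha':=\partial \Lambda=\pm\,\alpha\times A'\times\{z_0\}\ \pm\ \alpha\times\alpha'\times T\ \pm\ A\times\alpha'\times\{z_1\}
$$
is a cycle in $K_1*K_2$. Define $\beta*\beta'$ in $K_1'*K_2'$ in the same way.

By \eqref{joinproperty}, the second and third terms of \eqref{joinchain} are disjoint from $K_1'*K_2'$. Near the level $z_*$ the cycle $\beta*\beta'$ is $\pm\beta\times\beta'\times T$. So for the distinguished cycles of the two given links we have
$$
\lk(\alpha*\alpha',\beta*\beta')=\pm(A\times A')\cdot(\beta\times\beta')=\pm\lk(\alpha,\beta)\lk(\alpha',\beta').
$$
Thus, if the given links have ranks $\ell_1,\ell_2$ and bidegrees $(p_1,q_1)$, $(p_2,q_2)$, we obtain a link of rank $\ell_1\ell_2$ and bidegree $(p_1+p_2+1,\,q_1+q_2+1)$. Interchanging $K_2$ and $K_2'$ gives the second pair, with the same rank and with bidegree $(p_1+q_2+1,\,q_1+p_2+1)$. By \eqref{weight} the two weights add up to $xy\,w_1w_2$.
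\end{proof}

\section{Windows}\label{windowsection}

Next we show how sign conditions on the equations of a complete intersection force its real part to have homology. The conditions are strict inequalities on compact sets, so they persist when the equations are perturbed.

Let $(P_j)_{j\in J}$ be a finite family of real polynomials in $n$ variables. A \emph{window} for this family is a box $W\subset\R^n$ with the following data.
\begin{enumerate}
\item[(a)] A partition of the $n$ coordinates into nonempty blocks indexed by $J$. We write $W=\prod_{j\in J}D_j$ accordingly, with projections $\pr_j:W\to D_j$.
\item[(b)] For each $j\in J$, a link in $D_j$ with halves $K_j^+$ and $K_j^-$, such that $P_j>0$ on $\pr_j\inv K_j^+$ and $P_j<0$ on $\pr_j\inv K_j^-$.
\end{enumerate}
The \emph{weight} of the window is the product of the weights of its links. It is homogeneous of degree $n-|J|$. If $J=\emptyset$ then there is a window only for $n=0$, and its weight is $1$.

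\begin{prop}\label{homology}
Let $X\subset\proj^n$ be a nonsingular real complete intersection of dimension $m=n-r$, whose equations in the standard affine chart are $P_1,\dots,P_r$. Suppose that $(P_1,\dots,P_r)$ has finitely many pairwise disjoint windows of total weight $\sum_p w_p\,x^py^{m-p}$. Then $H_p(X(\R))$ has a direct summand isomorphic to $\Z^{w_p}$, for every $p$.
\end{prop}

\begin{proof}
Let $P=(P_1,\dots,P_r):\R^n\to\R^r$ and $Z=P\inv(0)$. Since $0$ is a regular value of $P$, the set $Z$ is an oriented $m$-manifold, and it is open in $X(\R)$.

For each link of each window, choose chains $A_\nu$, $B_\nu$ in the box of the link with $\partial A_\nu=\alpha_\nu$ and $\partial B_\nu=\beta_\nu$. We call them the \emph{spanning chains} of the link, and we say that $A_\nu$ and $B_\nu$ are \emph{partners}. Enlarge the boxes and the halves slightly, so that the spanning chains lie in the interiors of the boxes and their boundaries lie in the interiors of the halves. This can be done so that the windows remain disjoint and (b) still holds.

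Let $W=D_1\times\dots\times D_r$ be one of the windows, and let $E=E_1\times\dots\times E_r$, where $E_j$ is a spanning chain in $D_j$. Then $\partial E$ lies in
$$
K=\bigcup_j\pr_j\inv(K_j^+\cup K_j^-),
$$
which is disjoint from $Z$. So $E$ defines a class in $H_*(\R^n,\R^n\setminus Z)$. Let $\gamma(E)\in H_{\dim E-r}(Z)$ be its image under the Thom isomorphism. This class is supported in $W$. A link of bidegree $(p,q)$ and rank $\ell$ has $\ell$ spanning chains of dimension $p+1$ and $\ell$ of dimension $q+1$. Hence, over all the windows, there are exactly $w_p$ products $E$ for which $\gamma(E)$ has degree $p$.

Now we compute the intersection numbers of these classes in $Z$. Classes from different windows have disjoint supports. Let $E$ and $E'$ come from the same window, with $\gamma(E)$ and $\gamma(E')$ of complementary degrees. After a small translation of each $E_j'$, which does not change $\gamma(E')$, the chains $E_j$ and $E_j'$ are in general position. Their intersection $\Gamma_j=E_j\cdot E_j'$ is a relative cycle of the pair $(D_j,K_j^+\cup K_j^-)$. Let $u_r$ be a generator of $H^r(\R^r,\R^r\setminus 0)$. Then
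\begin{equation}\label{triple}
\gamma(E)\cdot\gamma(E')=\pm\,\langle P^*u_r,\ \Gamma_1\times\dots\times\Gamma_r\rangle ,
\end{equation}
because both sides count, with signs, the points of $E\cap E'\cap P\inv(v)$ for a small generic $v\in\R^r$.

Choose continuous functions $\varphi_j:D_j\to\R$ that are positive on $K_j^+$ and negative on $K_j^-$. By (b), the linear homotopy from $P|W$ to $\varphi_1\times\dots\times\varphi_r$ has no zero on $K$. So \eqref{triple} becomes
$$
\gamma(E)\cdot\gamma(E')=\pm\prod_j\,\langle\varphi_j^*u_1,\Gamma_j\rangle .
$$
The $j$th factor is zero unless $\Gamma_j$ is a $1$-chain. In that case it is, up to sign, the algebraic number of points of
$$
\partial\Gamma_j=\pm\,\partial E_j\cdot E_j'\ \pm\ E_j\cdot\partial E_j'
$$
that lie in $K_j^+$. If $\partial E_j$ and $\partial E_j'$ lie in the same half, this number is zero, since $\partial\Gamma_j$ has degree zero. If they lie in different halves, it is $\pm\lk(\partial E_j,\partial E_j')$. Therefore $\gamma(E)\cdot\gamma(E')=\pm1$ if $E_j$ and $E_j'$ are partners for all $j$, and $\gamma(E)\cdot\gamma(E')=0$ otherwise.

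By Poincar\'e duality in $Z$, a class $\gamma(E')$ of degree $m-p$ gives an element of $H^p_c(Z)$, and hence of $H^p(X(\R))$. These elements define a homomorphism $H_p(X(\R))\to\Z^{w_p}$ that takes the images of the $w_p$ classes $\gamma(E)$ of degree $p$ to a basis. So these images span a direct summand isomorphic to $\Z^{w_p}$.
\end{proof}

\section{Ordered families of polynomials}\label{constructionsection}

In this section we construct polynomials with many windows by induction on the number of variables. The coefficients of the polynomials of one family, with respect to the last variable, form the family of the previous step. To make the induction work we control the windows of all subfamilies at once, together with the signs of the remaining polynomials on these windows.

Define power series $A_e\in\Z[[x,y]]$ by $A_0=0$ and
\begin{equation}\label{Arecursion}
A_e=c_e+(x+y)\sum_{k=1}^{e-1}A_k+xy\sum_{k=1}^{e}A_kA_{k-1},\qquad e\geq1,
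\end{equation}
where $c_e$ is given by \eqref{ce}. These equations determine the homogeneous parts of the $A_e$ by induction on their degree, and all the coefficients are nonnegative. The three terms of \eqref{Arecursion} will correspond to Lemmas \ref{points}, \ref{suspension} and \ref{join}.

\begin{prop}\label{family}
Let $n\geq0$, let $I$ be a finite totally ordered set, and let $e_i\geq0$, $i\in I$, be integers. There exist real polynomials $P_i$, $i\in I$, in $n$ variables, and finitely many pairwise disjoint boxes in $\R^n$, each labelled by a subset of $I$ called its \emph{type}, with the following properties.
\begin{enumerate}
\item $\deg P_i\leq e_i$, and $P_i=1$ if $e_i=0$.
\item For every $J\subset I$, the boxes of type $J$ are windows for $(P_j)_{j\in J}$. Their total weight is the homogeneous part of degree $n-|J|$ of $\prod_{j\in J}A_{e_j}$.
\item If $W$ has type $J$ and $l\notin J$, then $P_l$ has no zero in $W$.
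\item If $W$ has type $J$, $l,l'\notin J$, $e_l\equiv e_{l'}\pmod 2$, and no element of $J$ lies between $l$ and $l'$, then $P_l$ and $P_{l'}$ have the same sign on $W$.
\end{enumerate}
\end{prop}

For $n=0$ we take $P_i=1$ for all $i$, and one box, of type $\emptyset$. In subsections \ref{polynomialsection}, \ref{boxsection} and \ref{verificationsection} we assume the proposition for $n$ and all ordered sets, and we prove it for $n+1$. We write the points of $\R^{n+1}$ as $(\xi,z)$, with $\xi\in\R^n$, and we identify $I$ with a set of integers.

\subsection{The polynomials}\label{polynomialsection}
Let
$$
I'=\{(i,k)\ |\ i\in I,\ 0\leq k\leq e_i\},
$$
and give $(i,k)$ the degree $e_i-k$. Order $I'$ first by $i$. For fixed $i$, list the even values of $k$ in increasing order, and then the odd values in increasing order. The induction hypothesis for $I'$ gives polynomials $Q_{i,k}(\xi)$ and boxes in $\R^n$, which we call the \emph{old boxes}.

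Choose $\delta\in(0,1]$ such that $|Q_{i,k}|\geq\delta$ on each of the finitely many compact sets where $Q_{i,k}$ is required to be nonzero, either by (3) or by condition (b) for a window. Choose $R\geq1$ such that $|Q_{i,k}|\leq R$ on all the old boxes, for all $(i,k)$. Choose an integer $M$ greater than all the $e_i$, and a number $\tau$ with $0<\tau<\delta/(MR)$. Define
\begin{equation}\label{Pdef}
P_i(\xi,z)=\sum_{k=0}^{e_i}\tau^{k^2+2Mik}\,z^k\,Q_{i,k}(\xi).
\end{equation}
Property (1) is clear.

For $z\neq0$ let $\sigma\in\{1,-1\}$ be the sign of $z$, and for $i\in I$ define the real number $s_i=s_i(z)$ by
$$
|z|=\tau^{-2(Mi+s_i)} .
$$

\begin{lem}\label{signs}
Let $\xi$ be a point of an old box, let $z\neq0$, and let $i\in I$.
\begin{enumerate}
\item[(i)] If $s_i\leq0$ and $|Q_{i,0}(\xi)|\geq\delta$, then $P_i(\xi,z)$ has the sign of $Q_{i,0}(\xi)$.
\item[(ii)] If $s_i\geq e_i$, then $P_i(\xi,z)$ has the sign $\sigma^{e_i}$.
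\item[(iii)] If $s_i=k\in\{0,\dots,e_i\}$ and $|Q_{i,k}(\xi)|\geq\delta$, then $P_i(\xi,z)$ has the sign of $\sigma^kQ_{i,k}(\xi)$.
\item[(iv)] If $k\in\{0,\dots,e_i-1\}$, $k\leq s_i\leq k+1$, and the numbers $\sigma^kQ_{i,k}(\xi)$ and $\sigma^{k+1}Q_{i,k+1}(\xi)$ have the same sign and absolute values at least $\delta$, then $P_i(\xi,z)$ has this sign.
\end{enumerate}
\end{lem}

\begin{proof}
With $s=s_i$ we have
$$
\tau^{s^2}P_i(\xi,z)=\sum_{h=0}^{e_i}\tau^{(h-s)^2}\sigma^hQ_{i,h}(\xi).
$$
In cases (i), (ii) and (iii), single out the term $h=0$, $h=e_i$ and $h=k$, respectively, and recall that $Q_{i,e_i}=1$. In case (iv), single out the two terms $h=k$ and $h=k+1$. Let $\lambda$ be the least exponent $(h-s)^2$ of a term that has been singled out. These terms have the asserted sign, and their sum has absolute value at least $\delta\tau^\lambda$. Every other term has exponent at least $\lambda+1$. So the sum of the other terms has absolute value at most $MR\tau^{\lambda+1}<\delta\tau^\lambda$.
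\end{proof}

Since $s_l=s_i+M(i-l)$, we have
\begin{equation}\label{ranges}
0\leq s_i\leq e_i\implies
\begin{cases}
s_l>e_l &\text{for } l<i,\\
s_l<0 &\text{for } l>i.
\end{cases}
\end{equation}

\subsection{The boxes}\label{boxsection}
There are no new boxes of type $\emptyset$. Let $J\subset I$ be nonempty, let $i$ be its least element, and let
$$
J_0=\{(j,0)\ |\ j\in J,\ j\neq i\}\subset I' .
$$
For $\sigma\in\{1,-1\}$ and $0\leq a<b\leq e_i$, let $T_\sigma[a,b]$ be the compact interval consisting of all $z$ of sign $\sigma$ with $a\leq s_i(z)\leq b$.

Every new box of type $J$ will have the form $W\times T_\sigma[a,b]$, where $W$ is an old box whose type is the union of $J_0$ and at most two elements of the form $(i,k)$. To each $j\in J\setminus\{i\}$ we assign the block and the link that $(j,0)$ has in $W$. Condition (b) then holds for $P_j$, by \eqref{ranges} and Lemma \ref{signs}(i). The block of $i$ consists of $z$ and the blocks of the elements $(i,k)$ in the type of $W$. It remains to specify the intervals and the link of $i$. There are three cases.

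\smallskip
\noindent\emph{Case 1. $W$ has type $J_0$, and $e_i\geq3$.}
By (3), each $Q_{i,k}$ has constant sign on $W$. No element of $J_0$ lies between two elements of the form $(i,k)$. So by (4) this sign depends only on the parity of $k$. Hence there is a unique $\sigma$ for which the signs of $\sigma^kQ_{i,k}$, $0\leq k\leq e_i$, alternate. We take the box $W\times T_\sigma[0,e_i]$.

Let $z_k$ be the point of $T_\sigma[0,e_i]$ where $s_i=k$. By Lemma \ref{signs}(iii), $P_i$ has constant sign on each set $W\times\{z_k\}$, and these signs alternate. So the link of Lemma \ref{points} satisfies (b). The weight of the new window is $c_{e_i}$ times the weight of $W$.

\smallskip
\noindent\emph{Case 2. $W$ has type $J_0\cup\{(i,k)\}$, with $1\leq k\leq e_i-1$.}
Any element of $I'$ between $(i,k-1)$ and $(i,k+1)$ has the form $(i,h)$ with $h\not\equiv k\pmod 2$, so it is not in the type of $W$. By (3) and (4), the polynomials $Q_{i,k-1}$ and $Q_{i,k+1}$ have the same constant sign $\eta$ on $W$. We take the two boxes $W\times T_\sigma[k-1,k+1]$, $\sigma=\pm1$.

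Let $K^\pm$ be the halves of the link of $(i,k)$ in $W$. By Lemma \ref{signs}(iii), $P_i$ has the sign $\sigma^{k+1}\eta$ at both ends of the interval, over all of $W$. By (iv), it has the same sign along the whole interval over the half $K^{\sigma\eta}$. By (iii), it has the opposite sign at the level $s_i=k$ over the half $K^{-\sigma\eta}$. So the link obtained by suspending $K^{\sigma\eta}$, with $z_*$ at the level $s_i=k$, satisfies (b). As $\sigma$ varies, each half is suspended once. By Lemma \ref{suspension}, the two new windows have total weight $x+y$ times the weight of $W$.

\smallskip
\noindent\emph{Case 3. $W$ has type $J_0\cup\{(i,k),(i,k+1)\}$, with $0\leq k\leq e_i-1$.}
We take the two boxes $W\times T_\sigma[k,k+1]$, $\sigma=\pm1$.

Let $K_1^\pm$ and $K_2^\pm$ be the halves of the links of $(i,k)$ and $(i,k+1)$ in $W$. Form the joins \eqref{joinset} with $z_0$ at the level $s_i=k$ and $z_1$ at the level $s_i=k+1$. By Lemma \ref{signs}(iii) and (iv), for $\theta=\pm1$ the polynomial $P_i$ has the sign $\theta$ over
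$$
K_1^{\theta\sigma^k}*K_2^{\theta\sigma^{k+1}} .
$$
For $\sigma=1$ halves of equal signs are joined, and for $\sigma=-1$ halves of opposite signs are joined. So we obtain the two links of Lemma \ref{join}, and they satisfy (b). The two new windows have total weight $xy$ times the weight of $W$.

\subsection{End of the proof}\label{verificationsection}
First we check that the new boxes are pairwise disjoint. Boxes that lie over different old boxes are disjoint. Boxes with different values of $i$ are disjoint by \eqref{ranges}. If the old box $W$ and the index $i$ are given, then the type of $W$ determines $J$, the case, and $k$. So there are at most two such boxes, and if there are two they lie on opposite sides of $z=0$.

Next we prove (2). It holds for $J=\emptyset$, since the empty product $1$ has no term of degree $n+1$. Let $J\neq\emptyset$, let $e=e_i$, and let $\Pi=\prod_{j\in J\setminus\{i\}}A_{e_j}$. If $e=0$ there are no boxes of type $J$, and $A_0=0$. Suppose $e\geq1$, and note that $c_1=c_2=0$. By the three cases above and property (2) for the old boxes, the total weight of the new boxes of type $J$ is the part of degree $n+1-|J|$ of
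$$
c_e\,\Pi+(x+y)\sum_{k=1}^{e-1}A_{e-k}\,\Pi+xy\sum_{k=0}^{e-1}A_{e-k}A_{e-k-1}\,\Pi .
$$
By \eqref{Arecursion} this series is $A_e\Pi$, as required.

Finally, let $W\times T_\sigma[a,b]$ be a new box of type $J$, and let $J'$ be the type of $W$. The first coordinate of every element of $J'$ belongs to $J$. Let $l\notin J$. If $l<i$, then $P_l$ has the sign $\sigma^{e_l}$ on the new box, by \eqref{ranges} and Lemma \ref{signs}(ii). If $l>i$, then $(l,0)\notin J'$, and by Lemma \ref{signs}(i) the sign of $P_l$ on the new box is the constant sign of $Q_{l,0}$ on $W$. This proves (3).

Let $l,l'$ be as in (4). Since $i$ does not lie between them, they are both less than $i$ or both greater than $i$. In the first case $\sigma^{e_l}=\sigma^{e_{l'}}$. In the second case no element of $J'$ lies between $(l,0)$ and $(l',0)$, and these have degrees $e_l$ and $e_{l'}$. So $Q_{l,0}$ and $Q_{l',0}$ have the same sign on $W$, by (4) for the old boxes. This proves (4), and with it Proposition \ref{family}. \qed

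\section{Real complete intersections}\label{mainsection}

We now combine Propositions \ref{homology} and \ref{family}. For $d\geq0$ let
\begin{equation}\label{Hseries}
H_d=\frac{(1+x)^d-(1+y)^d}{x(1+y)^d-y(1+x)^d}\ .
\end{equation}
The numerator and the denominator are divisible by $x-y$, and after this division the denominator has constant term $1$. So $H_d\in\Z[[x,y]]$.

\begin{thm}\label{main}
Let $m\geq1$, and let $\dd=(d_1,\dots,d_r)$ be a nonempty sequence of positive integers. There is a nonsingular real complete intersection $X\subset\proj^{m+r}$ of multidegree $\dd+2$ with the following property. For $p+q=m$, the group $H_p(X(\R))$ has a free direct summand whose rank is the coefficient of $x^py^q$ in $H_{d_1}\cdots H_{d_r}$. In particular, for every field $\F$,
\begin{equation}\label{individual}
b_p(X(\R);\F)\ \geq\ h_0^{p,q}(\dd),
\end{equation}
and
\begin{equation}\label{total}
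b_*(X(\R);\F)\ \geq\ N_m(\dd):=\sum_{m_1+\dots+m_r=m}\ \prod_{j=1}^r d_j(d_j-1)^{m_j},
\end{equation}
where the $m_j$ are nonnegative integers.
\end{thm}

\begin{proof}
Apply Proposition \ref{family} with $n=m+r$, $I=\{1,\dots,r\}$ and $e_j=d_j+2$. We obtain polynomials $P_1,\dots,P_r$ with pairwise disjoint windows whose total weight is the part of degree $m$ of $A_{d_1+2}\cdots A_{d_r+2}$. These boxes remain windows after a small change of the coefficients of the $P_j$. The $r$-tuples of real forms of degrees $d_j+2$ that define a nonsingular complete intersection form a nonempty Zariski open set, so they are dense. Thus we may assume that the homogenizations of the $P_j$ define a nonsingular complete intersection $X$ of multidegree $\dd+2$.

The first assertion now follows from Propositions \ref{homology} and \ref{comparison}. It implies \eqref{individual} and \eqref{total}, by the universal coefficient theorem and Proposition \ref{hodge}.
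\end{proof}

\begin{cor}\label{shift}
Suppose that $d_j\geq3$ for some $j$. Then the variety $X$ of Theorem \ref{main} satisfies
$$
B_m(\dd)\ \leq\ b_*(X(\R);\Q)\ \leq\ b_*(X(\R);\Z/2)\ \leq\ B_m(\dd+2).
$$
\end{cor}

\begin{proof}
The first inequality follows from \eqref{total} and Proposition \ref{smithbound}. The second follows from the universal coefficient theorem, and the third is the Smith--Thom inequality.
\end{proof}

\begin{cor}\label{ratio}
Let $\ee=(e_1,\dots,e_r)$, with $e_j\geq d\geq3$ for all $j$, and let $n=m+r$, $m\geq1$. There is a nonsingular real complete intersection $X\subset\proj^n$ of multidegree $\ee$ such that, for every field $\F$,
$$
b_*(X(\R);\F)\ \geq\ \Bigl(1-\frac2{d-1}\Bigr)^{n}B_m(\ee)\ \geq\ \Bigl(1-\frac{2n}{d-1}\Bigr)B_m(\ee).
$$
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $d_j=e_j-2$. Each term of the sum $N_m(\ee)$ is a product of $n$ factors of the form $e_j$ or $e_j-1$. In the corresponding term of $N_m(\dd)$ each factor is decreased by $2$, so it is multiplied by at least $1-2/(d-1)$. Finally, $N_m(\ee)\geq B_m(\ee)$ by Proposition \ref{smithbound}.
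\end{proof}

Thus the Smith--Thom inequality is asymptotically sharp, already for rational homology, along every sequence of dimensions and multidegrees for which $n/\min_j e_j\to0$. The codimension is allowed to vary.

\begin{example}
For all $n\geq2$ and $d\geq3$ there is a nonsingular real hypersurface $X$ of degree $d$ in $\proj^n$ with
$$
b_*(X(\R);\Q)\ \geq\ (d-2)(d-3)^{n-1}.
$$
For $d\geq n+1\geq 4$ this is at least $(1-2/n)^n\geq1/27$ times the Smith--Thom bound.
\end{example}

\begin{example}
In $\proj^{25}$, for any number $r\leq24$ of equations of any degrees $e_j\geq101$, there is a real complete intersection whose total rational Betti number is at least $(0.98)^{25}>3/5$ times the Smith--Thom bound.
\end{example}

\begin{rem}
Proposition \ref{family} gives windows for all subfamilies. So the $r$ hypersurfaces that define $X$ in Theorem \ref{main} can be chosen so that the conclusion of the theorem holds for every partial intersection simultaneously.
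\end{rem}

\section{Appendix: Hirzebruch's series}\label{appendix}

Here we compare the series $A_e$ of \eqref{Arecursion} with the series $H_d$ of \eqref{Hseries}, and we recall how the latter are related to Hodge numbers. For power series $F$ and $G$ we write $F\succeq G$ if all the coefficients of $F-G$ are nonnegative.

\begin{lem}\label{addition}
We have $H_0=0$ and
\begin{equation}\label{Hrecursion}
H_d=d+(x+y)\sum_{k=1}^{d-1}H_k+xy\sum_{k=1}^{d}H_kH_{k-1},\qquad d\geq1 .
\end{equation}
In particular $H_d\succeq0$.
\end{lem}

\begin{proof}
From \eqref{Hseries} we obtain
$$
\frac{1+xH_k}{1+yH_k}=\Bigl(\frac{1+x}{1+y}\Bigr)^k .
$$
Therefore
$$
(1+xH_k)(1+yH_{k-1})(1+y)=(1+yH_k)(1+xH_{k-1})(1+x).
$$
Expanding, and dividing the difference of the two sides by $x-y$, gives
$$
H_k-H_{k-1}=1+(x+y)H_{k-1}+xy\,H_kH_{k-1}.
$$
Summing over $k=1,\dots,d$ gives \eqref{Hrecursion}. The last assertion follows by induction on the degree of the homogeneous parts.
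\end{proof}

\begin{prop}\label{comparison}
For all $d\geq0$ we have $A_{d+2}\succeq H_d$. Hence $\prod_jA_{d_j+2}\succeq\prod_jH_{d_j}$.
\end{prop}

\begin{proof}
This is clear for $d=0$. For $d\geq1$ we have $c_{d+2}\geq d$, and all the $A_k$ have nonnegative coefficients. So \eqref{Arecursion} gives
$$
A_{d+2}\ \succeq\ d+(x+y)\sum_{k=1}^{d-1}A_{k+2}+xy\sum_{k=1}^{d}A_{k+2}A_{k+1}.
$$
Comparing this with \eqref{Hrecursion}, we obtain the inequality for the homogeneous parts of degree $\nu$, for all $d$ at once, by induction on $\nu$.
\end{proof}

Let $V$ be a nonsingular complex complete intersection of dimension $p+q$ and multidegree $\dd$, so that $h_0^{p,q}(\dd)=h^{p,q}(V)-\delta_{pq}$. Hirzebruch's formula \cite[\S22]{hirzebruch}, in the form given in \cite[Th\'eor\`eme 2.3]{deligne}, states that
\begin{equation}\label{hirzebruchformula}
\sum_{p,q\geq0}h_0^{p,q}(\dd)\,x^py^q=\frac{H_{d_1}\cdots H_{d_r}-1}{(1+x)(1+y)}\ .
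\end{equation}

\begin{prop}\label{hodge}
The coefficient of $x^py^q$ in $H_{d_1}\cdots H_{d_r}$ is at least $h_0^{p,q}(\dd)$. The sum of these coefficients over $p+q=m$ is $N_m(\dd)$.
\end{prop}

\begin{proof}
For the first assertion, multiply \eqref{hirzebruchformula} by $(1+x)(1+y)$ and use that the primitive Hodge numbers are nonnegative. For the second, divide the numerator and the denominator of \eqref{Hseries} by $x-y$ and set $x=y=t$. This gives
$$
H_d(t,t)=\frac{d}{1-(d-1)t}=\sum_{k\geq0}d(d-1)^kt^k .
$$
So the coefficient of $t^m$ in $\prod_jH_{d_j}(t,t)$ is $N_m(\dd)$.
\end{proof}

\begin{prop}\label{smithbound}
If $m\geq1$ and $d_j\geq3$ for some $j$, then $N_m(\dd)\geq B_m(\dd)$.
\end{prop}

\begin{proof}
Write $N_k=N_k(\dd)$. Let $\pi_k=\sum_{p+q=k}h_0^{p,q}(\dd)$ for $k\geq0$, let $\pi_{-1}=0$, and let $\mu_k=\pi_k+\pi_{k-1}\geq0$. By the Lefschetz hyperplane theorem and Poincar\'e duality, a complex complete intersection has torsion-free homology and $B_m(\dd)=\pi_m+m+1$. By \eqref{hirzebruchformula},
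$$
N_0=\mu_0+1,\qquad N_k=\mu_k+\mu_{k-1}\quad(k\geq1).
$$
Since $N_m\geq\pi_m+\mu_{m-1}$, it suffices to show that $\mu_k\geq k+2$ for all $k\geq0$.

The hypothesis on $\dd$ gives $N_0\geq3$ and $N_k\geq2N_{k-1}$ for $k\geq1$. Thus $\mu_0\geq2$. For $k\geq1$ we have $\mu_{k-1}\leq N_{k-1}$, and so
$$
\mu_k\ \geq\ N_k-N_{k-1}\ \geq\ N_{k-1}\ \geq\ 3\cdot2^{k-1}\ \geq\ k+2 .
$$
This proves the proposition.
\end{proof}

\end{document}
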